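# Quantitative PL bordism without bounded geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a null-bordant closed PL $n$-manifold triangulated with $N$ simplices bounds a PL manifold with at most $\exp(N^{C(n)})$ simplices. No assumption is made on the local geometry of the triangulation. In this generality only a recursive bound was known. We also show that the Riemannian complexity of a smooth manifold is at most exponential in a power of its PL complexity, and that an exponential cannot be avoided in this comparison. For smooth triangulations, both bounds become quasi-polynomial. The proof rebuilds the dual cells of the triangulation while controlling homological filling constants.

## 1. Introduction and main results

Gromov [Gr1, Gr2] asked how large a null-cobordism must be in comparison with its boundary. There are two usual ways to measure size.

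For a smooth manifold $M$, let $V(M)$ be the infimal volume of a metric with injectivity radius at least $1$ and sectional curvature in $[-1,1]$. The metric is required to be a product on a unit collar of the boundary. For a PL manifold $M$, let $\Delta(M)$ be the least number of simplices in a PL triangulation. A triangulation has *bounded geometry of type $L$* if each vertex lies in at most $L$ simplices.

Gromov conjectured a linear bound. Chambers, Dotterrer, Manin and Weinberger [CDMW] obtained smooth null-cobordisms of complexity $O(V(M)^{1+\epsilon})$. Manin and Weinberger [MW] proved the PL analogue for triangulations of a fixed type $L$. In dimension three they removed this restriction, improving the quadratic bound of Costantino and Thurston [CT].

In higher dimensions, arbitrary triangulations have remained out of reach. Cha and Lim [CL], and later Lim [Li], handle them with linear estimates. Their bordisms, however, end at another manifold, on which only the map to a classifying space has become trivial. Filling that manifold leads to the following question.

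**Question 1.1** ([MW, §1.1]). *How large must $\Delta(W)$ be, in terms of $\Delta(M)$, for a PL manifold $W$ bounding $M$?*

Manin and Weinberger observe that some recursive bound exists. They also mention a program which, if completed, would give a tower of exponentials.

### 1.1. Null-bordism for arbitrary triangulations

Our main result gives a single exponential in every dimension.

**Theorem A.** *If a closed PL $n$-manifold $M$ is null-bordant, then it bounds a PL manifold $W$ with*
$$\Delta(W)\le \exp\big(\Delta(M)^{C(n)}\big).$$
*This holds in both the oriented and the unoriented case.*

It rests on a comparison of the two complexities. For this comparison, [MW, §2.1] records no upper bound beyond dimension three.

**Theorem B.** *Every closed PL $n$-manifold $M$ has a PL triangulation with bounded geometry of type $L(n)$ and at most $\exp(\Delta(M)^{C(n)})$ simplices. Moreover $V(M)\le\exp(\Delta(M)^{C(n)})$ for every smoothing of $M$.*

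**Remark 1.2.** The exponential in Theorem B is necessary already for $n=8$; see Section 7. We do not claim that Theorem A is optimal, and we do not settle Gromov's linear conjecture.

### 1.2. Smooth triangulations and the geometry of links

Much less is lost when the triangulation is smooth, that is, when each closed simplex is smoothly embedded.

**Theorem C.** *Suppose that a closed smooth $n$-manifold $M$ has a smooth triangulation with $N\ge3$ simplices, of arbitrary local geometry. Then $V(M)\le\exp((\log N)^{C(n)})$. If $M$ is null-cobordant, it bounds a smooth manifold with a smooth triangulation of at most $\exp((\log N)^{C(n)})$ simplices.*

All three theorems follow from one statement, which involves two invariants of links.

The *filling constant* $\kappa(K)$ of a complex $K$ is the least number such that every real boundary $z$ bounds a chain of $\ell^1$-norm at most $\kappa(K)\|z\|_1$.

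For a triangulated 3-sphere $K$, consider the generic embeddings of $S^2\times I$ whose image contains the dual 2-skeleton. King's *polytopality* $p(K)$ is the least number of critical points, vertices included, that the $I$-coordinate can have on the dual graph. If $K$ has $t$ tetrahedra, then [Ki, Theorem 1.4]
$$t\le p(K)<2^{200t^2}.\tag{1.1}$$

**Theorem D.** *Let $M$ be a closed triangulated PL $n$-manifold. Suppose that $T\ge3$ bounds the number of simplices, the filling constant of every link, and the polytopality of every 3-dimensional link. Then $M\times I$ has a PL triangulation with at most $\exp((\log T)^{C(n)})$ simplices which is the given one on $M\times0$ and has bounded geometry of type $L(n)$ on $M\times1$.*

#### Method of the proof

We replace the dual cells of $M$, in order of dimension, by balls of bounded geometry. This scheme is suggested in [Gr1] and [MW], and it parallels the resolution of homology manifolds by Cohen [Co] and Sullivan [Su]. The boundary of each new ball is assembled from earlier ones. An exponential loss at each stage would therefore produce a tower.

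We avoid this by controlling filling constants along with sizes. In dimensions at least five we follow Kervaire–Milnor [KM] and Wall [Wa1]. Seysen's lattice reduction [Se] lets us choose the middle-dimensional surgeries so that both quantities grow only quasi-polynomially. In dimension four we use King's sweepouts instead, together with a way of subdividing polyhedra that keeps vertex degrees bounded.

#### Organization of the paper

Section 2 fixes conventions and discusses filling constants. Section 3 treats spheres of dimension at most three. Section 4 collects smooth and arithmetic preliminaries. In Section 5 we prove Theorems D and A, using a proposition proved in Section 6. Theorems B and C are proved in Section 7.

## 2. Filling constants

If Theorem D failed for some $n$, there would be pairs $(M_i,T_i)$ for which it fails with $L=C=i$. So it suffices to prove it along an arbitrary sequence, with constants depending on that sequence. From now on every object carries a suppressed index $i$.

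A quantity is *bounded* if it is bounded independently of $i$. It is *moderate* if it is at most $\exp((\log T_i)^C)$ for some $C$ independent of $i$. If $x\geq2$ is moderate, so are $x^c$ and $\exp(c\log^2x)$. All dimensions are bounded. Since our lemmas hold for every sequence, they hold uniformly over families: apply them to the worst member.

A simplicial complex is *sparse* if it has moderately many simplices and each vertex lies in boundedly many. Subdivisions are always linear.

We use real chain complexes of moderate dimension, on which all $\ell^p$-norms agree up to moderate factors. A differential is *gapped* if every $z$ in its image has a preimage of norm at most a moderate multiple of $\|z\|$. Equivalently, its nonzero singular values have moderate reciprocals. A complex is *gapped* if all its differentials are.

A *moderate equivalence* is a chain homotopy equivalence whose maps and homotopies have moderate norm. Gappedness of a differential is preserved by transposition and by moderate equivalences. A gapped complex is moderately equivalent to its homology, equipped with the quotient norm.

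**Lemma 2.1.**

1. *A complex of dimension at most $n$ with $N$ simplices has $\kappa\le N(n+1)^N$.*
2. *A subdivision of a simplex, or a geodesic triangulation of a round sphere, with $N\geq2$ simplices has $\kappa\le N^{C}$, where $C$ depends only on the dimension.*
3. *Let $\mathcal C$ be a regular cell complex of moderate size. Let $X$ be a complex of moderate size which is a union of subcomplexes $X_c$, $c\in\mathcal C$, having the same incidence relations as the closed cells. If all $X_c$ and all closed cells are acyclic and gapped, then $C_*(X)$ and $C_*(\mathcal C)$ are moderately equivalent. In particular, this applies to subdivisions of moderate size.*
4. *For a sparse oriented $q$-manifold, Poincaré–Lefschetz duality is a moderate equivalence, and $\partial_q$ is gapped.*
5. *Let $f$ be a chain map of moderate norm between gapped complexes. If the nonzero singular values of $f_*$ on homology have moderate reciprocals, then the cone of $f$ is gapped.*

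*Proof.* (1) is Cramer's rule.

For (2), cone a cycle from a generic point. Push the cone into the appropriate skeleton by radial projections, one dimension at a time, as in the Federer–Fleming deformation. Each step cuts each convex piece into $O(N)$ pieces whose images are convex. The resulting coefficients are therefore polynomially bounded.

For (3), the acyclic carrier construction has boundedly many stages, and each stage fills cycles inside one carrier.

In (4), the dual cells have bounded size, so (3) applies. The coefficients of a top-dimensional chain can be recovered from its boundary, up to a fundamental cycle, by summing along dual paths.

For (5), replace both complexes by their homology. ∎

## 3. Spheres of dimension at most three

A homeomorphism between sparse complexes is *sparse* if it is simplicial on sparse subdivisions. A sparse ball or sphere is *tame* if it is sparsely homeomorphic to a simplex or to the boundary of a simplex. Tame complexes are gapped by Lemma 2.1.

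Let $\mathcal C$ be a regular cell complex of dimension at most three with moderately many cells, each lying in boundedly many closed cells. A *resolution* of $\mathcal C$ replaces the cells, in order of dimension, by tame balls whose boundaries are the complexes already built. The goal of this section is the following.

**Theorem 3.1.** *If $K$ is a triangulated 3-sphere and $p(K)$ is moderate, then every resolution of the dual cell complex of $K$ is tame.*

### 3.1. Subdivisions of bounded degree

A family of compact convex polytopes is *sparse* if it has moderately many members, each cut out by boundedly many inequalities, and each point lies in boundedly many members. No metric condition is imposed. The next lemma is a generic form of cylindrical decomposition.

**Lemma 3.2.** *Given a sparse family $\mathcal P$ in the cube $I^d$, there are moderately many hyperplanes $H_1,\dots,H_s$ with the following properties. Each point of the cube lies on boundedly many of them. For every $j$, the decomposition $\mathcal A_j$ of the cube by $H_1,\dots,H_j$ is a sparse family. Each closed cell of $\mathcal A_s$ meets boundedly many members of $\mathcal P$.*

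*Proof.* We use induction on $d$, the case $d=0$ being trivial. Enlarge each $P\in\mathcal P$ slightly to a polytope $P^+$ with $P\subset\operatorname{int}P^+$. By compactness we can keep the family sparse. We can also make the facet hyperplanes generic, so that they are graphs of affine functions $f_a$ on $I^{d-1}$. Adjoin the constant functions $0$ and $1$.

By genericity, only boundedly many pairs $f_a,f_b$ agree at any one point. So the sets $\{f_a=f_b\}$ form a sparse family in $I^{d-1}$. Apply the induction hypothesis to it. List first the resulting vertical hyperplanes, and then the graphs of the $f_a$.

Over a cell of the base, all but boundedly many pairs of functions are strictly ordered. The graphs bounding a given cell from above meet pairwise over its base cell, so there are boundedly many of them. The same holds below. Hence every $\mathcal A_j$ is sparse. Finally, a cell of $\mathcal A_s$ which meets $P$ is contained in $P^+$. ∎

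**Lemma 3.3.** *Let $X$ be a sparse complex.*

1. *For any sparse family of polytopes in the simplices of $X$, there is a sparse subdivision in which all of them are subcomplexes.*
2. *If $Z$ is a sparse subdivision of $X$, then $X\times I$ has a sparse subdivision with $X$ at one end and $Z$ at the other.*

*Proof.* Embed $X$ linearly in a cube of bounded dimension.

(1) Add the simplices of $X$ to the family and apply Lemma 3.2. Cut each cell $c$ of $\mathcal A_s$ by the defining hyperplanes of all members that meet a cell having $c$ as a face. There are boundedly many such hyperplanes, and they are also used for each face of $c$. Triangulate the pieces by coning, in order of dimension.

(2) Apply Lemma 3.2 to the simplices of $Z$, and consider the overlays
$$X,\ X\cap\mathcal A_1,\ \dots,\ X\cap\mathcal A_s,\ Z\cap\mathcal A_s,\ \dots,\ Z\cap\mathcal A_1,\ Z.$$
Of any two consecutive terms, one refines the other, cutting each cell into boundedly many cells. Join the two by prisms over the coarser one. Then triangulate by coning, leaving the two ends unchanged. ∎

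By (1), a homeomorphism is sparse as soon as it is linear on the members of a sparse covering family. In particular, a composition of boundedly many sparse homeomorphisms is sparse. By (2), every tame sphere is the boundary of a tame ball: attach two collars and a simplex.

### 3.2. Extending homeomorphisms

We use Floater's form of Tutte's theorem [Fl]. Take a triangulated disc in which no interior edge joins two boundary vertices. Map its boundary homeomorphically, and linearly on edges, onto the boundary of a convex polygon. Place each interior vertex at a prescribed strictly positive weighted average of its neighbours. The result is a linear embedding.

**Lemma 3.4.**

1. *Sparse balls and spheres of dimension at most two are tame.*
2. *An orientation-preserving sparse self-homeomorphism $g$ of $\partial\Delta^3$ extends to a sparse self-homeomorphism of $\partial\Delta^3\times I$ which is the identity on the other end.*
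3. *A sparse homeomorphism between the boundaries of tame balls of dimension at most three extends to a sparse homeomorphism of the balls.*

*Proof.* Dimension one is clear. After subdividing, Floater's theorem gives (1), and also (3) for discs. For 3-balls, (3) follows from (2).

To prove (2), choose a small triangle on which $g$ is linear. Compose $g$ on both sides with homeomorphisms of bounded complexity, so that it becomes the identity outside one face $F$. These homeomorphisms fall into finitely many combinatorial types. Each is isotopic to the identity, so (2) holds for them.

Now the identity and $g$ are two linear embeddings of one sparse triangulation of $F$. After barycentric subdivision, both arise from positive weights. Following an idea of Erickson and Lin [EL], change the weights locally, one vertex at a time. This gives embeddings $g_0=\mathrm{id},g_1,\dots,g_s=g$.

Consecutive linear systems differ in one equation, so at each step all vertices move in a common direction. In suitable coordinates,
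$$g_jg_{j-1}^{-1}(x,y)=(\phi(x,y),y),$$
where $\phi$ is increasing in $x$. For a large constant $R$, put
$$\phi_t=\operatorname{median}(x-Rt,\ \phi,\ x+Rt),\qquad 0\le t\le1 .$$
This defines a PL isotopy from $g_{j-1}$ to $g_j$ which fixes $\partial F$. It has at most three linear pieces over each triangle. Concatenate these isotopies. ∎

It follows that resolutions exist. It also follows, cell by cell, that any two resolutions of $\mathcal C$ are sparsely homeomorphic.

**Lemma 3.5.**

1. *Suppose a sparse 3-ball is cut by disjoint properly embedded discs into tame balls, each meeting boundedly many of the discs. Then it is tame.*
2. *Suppose a sparse 3-sphere is cut by disjoint spheres into pieces, each sparsely homeomorphic to a punctured sphere with a triangulation of bounded size. Then it is tame.*

*Here the discs and spheres are subcomplexes.*

*Proof.* In both cases the pieces are arranged in a tree. Cut a 2-disc by disjoint chords in the pattern of this tree, and multiply by $I$. This gives a tame model for (1). Its double is a tame model for (2).

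Choose coherently oriented sparse homeomorphisms from the walls to the model walls. We extend them over each piece separately. In (1), cut the rest of the boundary of the piece into discs along boundedly many arcs, and apply Lemma 3.4(3) first to those discs and then to the ball. In (2), take an orientation-preserving sparse homeomorphism to the model piece which matches the holes, and correct it in collars by Lemma 3.4(2). The extensions fit together. ∎

### 3.3. Proof of Theorem 3.1

Let $\mathcal C$ be the dual complex and $\Gamma$ its 1-skeleton. Let $h$ be the height function of a sweepout realizing $p=p(K)$. We may perturb it, without creating critical points on $\Gamma$, so that the critical points on the 2-skeleton have distinct heights. We may also assume that each one changes the level curves in a 2-cell by at most one birth, death or reconnection.

Call a critical point an *event* if it lies on $\Gamma$, or if it is a saddle in a 2-cell at which two different level arcs meet. Closed level curves do not count as arcs.

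There are $O(p)$ events. Indeed, the level arcs cut each 2-cell into lower and upper polygons. A saddle event merges two lower polygons, and the number of lower polygons can increase only at a critical point on $\Gamma$.

Take the level spheres just below and just above each event. Each meets $\Gamma$ in $O(p)$ points. Compress their union along innermost circles in the 2-cells, and then inside the 3-cells. Discard the components that miss $\Gamma$. We obtain a family $\mathcal S$ of disjoint spheres which meets the 2-cells in the original arcs and meets the 3-cells in discs.

Cutting along $\mathcal S$ gives a regular cell complex $\mathcal C'$ of moderate size. Let $X$ be a resolution of $\mathcal C'$.

Consider the cells between two consecutive chosen levels. Every piece of a 2-cell is a rectangle between parallel arcs, apart from boundedly many *exceptional* polygons. These come from the event between the levels, if there is one, and they have boundedly many sides. A piece of a 3-cell which has no exceptional face is a prism. There are boundedly many other pieces. The boundary of each consists of boundedly many exceptional polygons, strips of rectangles, and discs of $\mathcal S$.

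By Lemma 3.5(1), every 3-cell of $\mathcal C$ is a tame ball in $X$. So $X$ is also a resolution of $\mathcal C$, and it suffices to show that $X$ is tame.

Let $Y$ be a piece of $X$ cut along $\mathcal S$. It is a punctured sphere. From each non-prismatic 3-cell of $Y$, shave off a thin prism along each strip of rectangles. The cell structure of $Y$ then takes the form
$$(F\times I)\cup E,$$
where $E$ has boundedly many cells and $F$ is a subcomplex of a union of 2-spheres whose frontier has boundedly many edges. By Lemma 3.5(1) and the uniqueness of resolutions, we may replace $Y$ by a resolution of this structure which is a product on $F\times I$.

Cut the resolved $F$ into boundedly many discs. These discs are tame, as are their products with $I$. Thus $Y$ is a resolution of a cell complex with boundedly many cells. By uniqueness again, it is sparsely homeomorphic to a complex of bounded size. Lemma 3.5(2) completes the proof. ∎

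## 4. Smooth and arithmetic preliminaries

### 4.1. Triangulation and smoothing

Call a smooth triangulation of a Riemannian manifold *uniform* if it has bounded geometry, is bi-Lipschitz with bounded constants for unit simplices, and has bounded derivatives up to order three on simplices. The following is a form of [At, Theorem 2.1] and [MW, Appendix A].

**Lemma 4.1.**

1. *Let $K$ be a closed sparse PL manifold with a given smoothing. Then a subdivision of $K$, cutting each simplex into boundedly many, uniformly triangulates a Riemannian manifold diffeomorphic to that smoothing. The reciprocal of its injectivity radius, its curvature, and each derivative of its curvature are bounded.*
2. *Suppose a Riemannian manifold has such bounds up to a sufficiently high fixed order and has a unit product collar. Then any uniform triangulation of its boundary extends, after a bounded subdivision, to a uniform triangulation.*

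*Proof.* (1) Colour the vertices with boundedly many colours so that nearby vertices have different colours. Smooth neighbourhoods of the skeleta in order of dimension. Inductively, only finitely many coloured configurations occur around a $j$-simplex. For each of them there are finitely many concordance classes of extensions over the simplex, because $\pi_j(PL/O)$ is finite. Fix one representative of each class. By concordance extension [HM], we can use these representatives and stay in the given concordance class. The result has finitely many local models, and a partition of unity supplies the metric.

(2) Run Whitehead's construction [Mu, §10], starting from the collar. Use uniform charts divided into boundedly many families of widely separated charts, and treat each family at once. Each round requires a secant approximation and an overlay with a grid. The derivative bounds make a bounded subdivision sufficient for the approximation. After rounding vertices to a fixed lattice, the overlay has finitely many local shapes. ∎

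### 4.2. Moderate manifolds

A compact Riemannian manifold is *moderate* if the following are moderate: its volume, each covariant derivative of its curvature, the reciprocal of its injectivity radius, and the reciprocal of the width of a product collar. A smooth map is *moderate* if each of its derivatives is. For a Lipschitz map we mean that its Lipschitz constant is moderate. For embeddings we also require a moderate Lipschitz inverse. For transverse intersections we require angles with moderate reciprocals.

After a moderate rescaling, a moderate manifold has a uniform triangulation. By simplicial approximation, its chain complex is well defined up to moderate equivalence. We use three standard tools.

**(T1) Calculus.** Mollification, partitions of unity and the inverse function theorem have polynomial estimates. So moderate Lipschitz maps can be smoothed, moderate embeddings have moderate tubular neighbourhoods, and attaching handles along moderate embeddings preserves moderateness. A moderate manifold embeds moderately in a Euclidean space of bounded dimension; compare [CDMW].

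**(T2) General position.** A moderate map can be put in moderate general position with respect to itself and to a moderate submanifold. This can be done relative to a region where it is already in general position. The domain may be a union of moderately many spheres or discs.

To see this, embed the domain by (T1). Perturb the map by polynomials of bounded degree in the ambient coordinates, using cutoffs, and project back to the target. There are boundedly many parameters. By Yomdin's quantitative Sard theorem [Yo], the parameters which fail to give transversality at scale $\delta$ have measure at most a moderate multiple of $\delta^a$, where $a>0$ is fixed. Apply this first to 1-jets and then to pairs and triples of points, with $\delta^{-1}$ moderate. In the same way, a moderate Lipschitz map of a sparse complex can be pushed off a moderate submanifold whose codimension exceeds its dimension.

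**(T3) Null-homotopies.** Let $Y$ be a fixed simply connected finite complex which is rationally a product of Eilenberg–MacLane spaces through dimension $j$. Then a null-homotopic $L$-Lipschitz map $S^j\to Y$ has a $C(L+1)$-Lipschitz null-homotopy [CDMW, Theorem B].

We use this for odd spheres, for oriented Grassmannians of large corank, and for Stiefel manifolds in their range of connectivity. Parallel transport along a null-homotopy of the classifying map shows that a trivial moderate vector bundle over a sphere or disc is moderately trivial.

### 4.3. Lattices

Seysen [Se] proved that every Euclidean lattice of rank $r\geq2$ has a basis $e_i$, with dual basis $e_i^*$, such that
$$|e_i|\,|e_i^*|\le\exp(C\log^2r).$$
Suppose that $r$ is moderate, and that all nonzero vectors of the lattice and of its dual have lengths with moderate reciprocals. Then all $e_i$ and $e_i^*$ have moderate length.

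A Euclidean norm is *adapted* to a nondegenerate symmetric or alternating form if the form identifies the space isometrically with its dual. Polar decomposition produces an adapted norm from any given Euclidean norm.

**Lemma 4.2.** *Let $\Lambda$ be a unimodular lattice of moderate rank $2r$, either alternating or even symmetric of signature zero. Suppose it is generated by vectors which are moderate in an adapted norm. Then it has a hyperbolic basis $a_i,b_i$ of moderate vectors.*

*Proof.* We first show that, for any adapted norm, there is a primitive isotropic vector of length at most $(2r)^C$. In the alternating case this is Minkowski's theorem.

In the symmetric case, any vector of length less than $1$ is isotropic. If there is no such nonzero vector, then self-duality and transference [Ba] give covering radius $O(r)$. Round suitably long orthogonal eigenvectors to lattice points. This gives an indefinite nondegenerate sublattice of rank $\min(2r,6)$ with a basis of polynomial length. It is isotropic, by Meyer's theorem or because it has finite index in $\Lambda$. Cassels' bound for the least zero of an integral form [Ca, Chapter 6], which is polynomial in fixed rank, gives the required vector $x$.

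The induced norm on $x^\perp/x$ is again adapted. Iterating, we obtain a primitive Lagrangian $L$ with a basis whose Gram–Schmidt lengths are at most $(2r)^C$. So nonzero vectors of $L^*$ have length at least $(2r)^{-C}$. Every nonzero vector of $\Lambda$ pairs nontrivially with a moderate generator, so its length has moderate reciprocal.

Seysen's theorem now gives a moderate basis $a_i$ of $L$ with moderate dual basis. Lift the dual basis through the isometry $\Lambda/L\cong L^*$, and reduce modulo $L$ to obtain moderate vectors $b_i$. Finally, subtract moderate multiples of the $a_j$ to make the $b_i$ isotropic and mutually orthogonal. ∎

**Lemma 4.3.** *Let $G$ be a finite abelian group with $\log|G|$ moderate. Equip it with a nonsingular alternating $\mathbb Q/\mathbb Z$-valued form, or with a nonsingular $\mathbb Q/2\mathbb Z$-valued quadratic form. Then there is an integer matrix $Q$ of moderate size, respectively alternating or even symmetric, such that $G\cong\operatorname{coker}Q$, the matrix $Q^{-1}$ represents the form, and both $Q$ and $Q^{-1}$ have moderate entries.*

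*Proof.* The form is an orthogonal sum of forms on groups with at most two generators [Wa2]. Each summand is the discriminant form of a lattice of bounded rank. This is immediate in the alternating case, and is [Ni, Corollary 1.10.2] in the other. Hermite reduction [Ca, Chapter 9] gives each such lattice a Gram matrix whose entries are polynomial in the order of the summand.

Next we shrink the entries by adding hyperbolic planes $\langle u,v\rangle$. If $e_i\cdot e_j=a$ with $i\ne j$, replace $e_i$ and $e_j$ by
$$e_i-2u,\qquad e_j+\lfloor a/2\rfloor v .$$
The entry $a$ becomes $0$ or $1$. The new entries are, up to sign, $1$, $2$ and $\lfloor a/2\rfloor$. If $e_i\cdot e_i=2a$, replace $e_i$ by $e_i-u+av$, which moves the large entry off the diagonal. After moderately many steps, all entries have absolute value at most $2$.

The basis vectors are now moderate in the associated adapted norm. So nonzero vectors of the dual lattice, which contains the lattice, have lengths with moderate reciprocals. In a Seysen basis, the Gram matrices of the basis and of its dual are both moderate. ∎

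## 5. Quantitative PL bordism

The remaining ingredient is the following proposition, whose proof is given in Section 6.

**Proposition 5.1.** *A sparse gapped PL sphere of dimension $m\ge4$ is the boundary of a sparse gapped PL ball.*

*Proof of Theorem D.* For a simplex $\sigma$ of codimension $q$, let $D(\sigma)$ be its dual $q$-cell in the barycentric subdivision. By induction on $q$, we construct sparse gapped PL $q$-balls $R(\sigma)$ with
$$\partial R(\sigma)=\bigcup_{\tau>\sigma}R(\tau).$$
By starring interior simplices, we may always take the boundary to be a full subcomplex.

Each dual cell lies in at most $2^{n+1}$ closed dual cells, so the union above is sparse. It is a PL sphere, since it is a complex of PL balls with the same incidences as $\partial D(\sigma)$.

For $q\le3$, choose tame balls, using Lemmas 3.3 and 3.4. For $q=4$, the union is a resolution of the dual complex of the link of $\sigma$. It is tame by Theorem 3.1, so it bounds a tame ball.

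Suppose $q\ge5$. The cellular chain complex of $\partial D(\sigma)$ is the transpose of the chain complex of the link of $\sigma$. That of a closed cell $D(\tau)$ is the transpose of the augmented chain complex of the link of $\tau$. All these are gapped by hypothesis. By Lemma 2.1(3), $\partial R(\sigma)$ is gapped, and Proposition 5.1 provides $R(\sigma)$.

There are at most $n$ rounds, so $R=\bigcup_\sigma R(\sigma)$ is sparse.

Finally, define $P(\sigma)$ inductively as the cone on
$$D(\sigma)\cup R(\sigma)\cup\bigcup_{\tau>\sigma}P(\tau).$$
This complex of PL balls has the same incidences as $\partial(D(\sigma)\times I)$, so it is a PL sphere. Hence the $P(\sigma)$ form a PL triangulation of $M\times I$ of moderate size. It joins $R$ to the barycentric subdivision of $M$. Attach the standard collar between that subdivision and $M$. ∎

*Proof of Theorem A.* Take a triangulation with $N=\Delta(M)$ simplices. By Lemma 2.1(1) and (1.1), Theorem D applies with $T=2^{CN^2}$. It gives a cylinder with at most $\exp(N^{C(n)})$ simplices, whose far end has bounded geometry of type $L(n)$.

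By [MW, Theorem 1.1 and Main Theorem], a null-bordant PL $n$-manifold of fixed type with $v$ simplices has a filling with $O(v^2)$ simplices, oriented if required. Attach such a filling to the cylinder. ∎

## 6. Construction of contractible fillings

We prove Proposition 5.1. By Lemma 4.1(1), the given sphere $K$ becomes a moderate gapped Riemannian manifold $S$ diffeomorphic to $S^m$. Put $q=m+1$ and $k=\lfloor q/2\rfloor$. We will construct a moderate, gapped, contractible manifold $D$ whose boundary is moderately diffeomorphic to $S$.

This suffices, for the following reason. Attach a collar interpolating the two boundary metrics, and rescale by a moderate integer $\lambda$. The $\lambda$-fold edgewise subdivision of the uniform triangulation of $S$ is then uniform. Extend it by Lemma 4.1(2), and join it to $K$ by Lemma 3.3(2). The result is a sparse gapped contractible PL manifold bounded by $K$. Coning off $K$ gives a PL homotopy sphere of dimension $q\ge5$, which is standard. So the filling is a PL ball by Newman's theorem.

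### 6.1. A framed filling

Embed $S$ moderately in $\mathbb R^s$, with $s-m$ large and odd. Its normal bundle is trivial. Let $g\colon S\to Y$ be a moderate classifying map to an oriented Grassmannian of large corank. We construct a moderate null-homotopy of $g$ over successive skeleta. The 1-skeleton is handled by (T3).

Suppose $g$ is constant on the $(j-1)$-skeleton, where $j\ge2$. The obstruction cocycle $c\in C^j(S;\pi_jY)$ has moderate values, because $\pi_jY\otimes\mathbb Q$ is detected by integrating closed forms. It is a coboundary: for $j<m$ the cohomology vanishes, and for $j=m$ the map $g$ is null-homotopic.

Moreover $c$ has a moderate primitive. This is automatic for finite coefficients. For integer coefficients, take a moderate real primitive $b$, using the gap, and any integral primitive $b'$. Then $b-b'=\delta a$ for a real cochain $a$, and $b'+\delta\lfloor a\rfloor$ is a moderate integral primitive.

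Alter $g$ by a homotopy which sweeps the $(j-1)$-simplices through moderate representatives of this primitive. Then contract $g$ on each $j$-simplex by (T3). After $m$ rounds we have a moderate normal framing.

The framed bordism class of $S$ lies in the image of the $J$-homomorphism, which is finite. So we can make it zero by twisting the framing in a small disc by one of finitely many maps. The Pontryagin–Thom map $S^s\to S^{s-m}$ is then moderate and null-homotopic. Extend it by (T3), and take a transverse preimage by (T2). This gives a connected moderate manifold $W^q$ bounded by $S$, with a moderate stable framing.

### 6.2. Surgery below the middle dimension

Call $W$ *moderately $j$-connected* if the inclusion of its $j$-skeleton has a moderate null-homotopy. The manifold above is moderately $0$-connected.

Suppose $W$ is moderately $(j-1)$-connected. Then the inclusion of the $j$-skeleton is moderately homotopic to a map through a wedge of moderate $j$-spheres, one for each $j$-simplex. We call these the *generating spheres*. In particular, every moderate integral $j$-cycle is represented by a moderate sphere.

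For $j\le k-1$, make the generating spheres disjoint and embedded by (T2). The obstruction to framing a sphere compatibly with the stable framing of $W$ is a map from $S^j$ to a $(q-j-1)$-connected Stiefel manifold. By (T3), we obtain moderate normal framings such that the stable framing extends moderately over the trace $Z$ of surgery.

Let $W'$ be the result of surgery. In $Z$, the $j$-skeleton of $W'$ can be pushed into $W$ and then contracted using the cores of the handles. Since $2j+2<q+1$, this null-homotopy can be pushed off the cores and into $W'$. Thus $W'$ is moderately $j$-connected. We may therefore assume that $W$ is moderately $(k-1)$-connected.

**Lemma 6.1.** *Let $W$ be a moderate, moderately $(k-1)$-connected $q$-manifold bounded by $S$. Then $\partial_j$ is gapped for $j\le k$ and for $j\ge q-k+1$. Thus $W$ is gapped if $q=2k$. If $q=2k+1$, it is gapped provided $\partial_{k+1}$ is.*

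*Proof.* The null-homotopy gives the first range. Duality gives the second range for the pair $(W,S)$. A relative filling of a cycle of degree less than $m$ differs from an absolute filling by a cycle in $S$, and that cycle can be filled moderately in $S$. The top differential is covered by Lemma 2.1(4). ∎

### 6.3. The even-dimensional case

Let $q=2k\ge6$. If $k$ is odd and $k\ne3,7$, let $\psi$ be the Kervaire–Milnor quadratic function on $H_k(W)$. It vanishes on a class exactly when an embedded representative has trivial normal bundle [KM, §8].

The boundary of $W$ is the standard sphere. So the signature of $W$, or the Arf invariant of $\psi$, is a multiple of that of a fixed $(k-1)$-connected parallelizable manifold bounded by the standard sphere. The multiple is moderate. After boundary connected sums, we may assume that this invariant vanishes.

The lattice $H_k(W)$ is generated by the classes of the generating spheres, which have moderate norm. By Lemmas 6.1 and 2.1(4), the intersection form and its inverse are moderate. So the associated adapted norm is moderately equivalent to the quotient norm. Lemma 4.2 gives a moderate hyperbolic basis $a_1,b_1,\dots,a_r,b_r$. When $\psi$ is present, the usual changes of basis within planes and pairs of planes arrange that $\psi(a_i)=0$.

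Each $a_i$ has a moderate real representative. Rounding the coefficients of a boundary gives a moderate integral representative, and hence a moderate sphere. Put these spheres in general position. Add moderately many local double points so that all intersections and self-intersections cancel in pairs.

Choose generic Whitney arcs. Moderate simple connectivity provides moderate Whitney discs. Since $k\ge3$, (T2) makes these discs disjoint, embedded, and disjoint from the spheres in their interiors. The Whitney framings extend moderately by (T3), because $V_{k-1}(\mathbb R^{2k-2})$ is simply connected. Perform all the Whitney moves simultaneously, in disjoint moderate tubular neighbourhoods.

We obtain disjoint moderate embedded spheres with stably trivial normal bundles. These bundles are trivial. For $k$ even the Euler number is $a_i\cdot a_i=0$, for $k=3,7$ there is no obstruction, and otherwise $\psi(a_i)=0$. Frame them moderately by (T3), and let $D$ be the result of surgery. It is contractible by [KM, Lemma 7.1] and duality.

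To see that $D$ is gapped, let $Z$ be the trace. Its chain complex is the cone of the map $\mathbb R^r\to C_*(W)$ given by the $a_i$. The $a_i$ have moderate duals, so Lemma 2.1(5) shows that $Z$ is gapped. The $b_i$ form a basis of $H_k(Z)$.

The pair $(Z,D)$ has $r$ handles of index $k$, and the map $H_k(Z)\to H_k(Z,D)$ is $x\mapsto(x\cdot a_i)_i$. This map has a moderate inverse. A second application of Lemma 2.1(5) shows that $D$ is gapped.

### 6.4. The odd-dimensional case

Let $q=2k+1\ge5$ and $\varepsilon=(-1)^{k+1}$. Surgery on a moderate framed link of $k$-spheres preserves moderate $(k-1)$-connectivity, by general position. For such a link, write $E$ for its exterior and $\lambda_i,\mu_i$ for its longitudes and meridians.

We can change the linking numbers by any moderate integer matrix $c$ with $c^T=\varepsilon c$ and even diagonal. For the off-diagonal entries, band components to meridians of other components along generic arcs. For the diagonal when $k$ is odd, twist the framings by multiples of the clutching map of $TS^{k+1}$. These operations are moderate. They preserve homotopy classes, and they preserve compatibility with the stable framing.

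**First surgery: creating a gap.** Take the generating $k$-spheres, disjointly embedded and compatibly framed. Every real $k$-cycle in $E$ is moderately homologous in $W$ to a combination of these spheres. By excision, it is moderately homologous in $E$ to a combination
$$\sum x_i\lambda_i+\sum y_i\mu_i.$$
Here and below, the chains and coefficients are bounded by moderate multiples of the norm of the cycle.

The boundary $\partial E$ is gapped and has no homology in degree $k-1$. Hence every relative $k$-cycle of $(E,\partial E)$ bounds moderately. By duality, $\partial_{k+1}$ is gapped on $E$. Both conclusions remain valid after the link is changed as above.

The pairs $(x,y)$ which vanish in $H_k(E;\mathbb R)$ form a Lagrangian $L\subset\mathbb R^r\oplus\mathbb R^r$. It has the form
$$L=\{(x,Ax+v)\mid x\in F,\ v\in F^\perp\},$$
where $A$ is an $\varepsilon$-symmetric operator on the space $F$ of relations among the spheres in $H_k(W;\mathbb R)$. If $\varepsilon=-1$, add a trivial sphere when necessary so that $\dim F$ is even.

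Write $A=U|A|$, where $U$ is an $\varepsilon$-symmetric isometry of $F$, and extend $U$ by zero on $F^\perp$. Choose an admissible integer matrix $c$ with $\|c-4rU\|\le r$. For $(x,y)\in L$ we have
$$|y+cx|\ \ge\ \sqrt{16r^2|x|^2+|y|^2}-r|x|\ \ge\ \tfrac12\big(|x|+|y|\big).$$

Changing the linking numbers by $\pm c$, with the appropriate sign, replaces $L$ by $\{(x,y+cx)\}$. By the inequality, this is the graph of a moderate linear map over the meridian coordinates. So each meridian is now moderately homologous to a moderate combination of longitudes.

Do surgery on the link, and call the result $W_1$. Every real $k$-cycle in $W_1$ can be pushed into $E$, and therefore bounds moderately. By Lemma 6.1, $W_1$ is gapped and rationally acyclic. It is also stably parallelizable.

**Second surgery: killing torsion.** The group $G=H_k(W_1;\mathbb Z)$ is finite, and $\log|G|$ is moderate by Hadamard's inequality. Every element has a moderate integral representative: write a cycle as a real combination of boundaries of simplices, and subtract the integer parts. So every element is represented by a moderate embedded sphere. Its normal bundle is in the stable range, hence trivial.

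The linking form on $G$ has the following additional structure.

- For $k$ even, framed spheres have self-linking number zero, so the form is alternating.
- For $k$ odd and $k\ne3,7$, a change of framing or a crossing change alters self-linking by an even integer. So self-linking defines a quadratic form with values in $\mathbb Q/2\mathbb Z$.
- For $k=3,7$, choose any quadratic refinement [Wa2]. Here a change of framing can alter self-linking by any integer.

Take the matrix $Q$ from Lemma 4.3, and represent the corresponding generators of $G$ by a moderate framed link. Its rational linking matrix $B$ is moderate because $W_1$ is gapped. After adjusting parities when $k=3,7$, the difference $B-Q^{-1}$ is an admissible moderate integer matrix. Change the link so that $B=Q^{-1}$, and let $D$ be the result of surgery.

The meridians freely generate a subgroup of index $|G|$ in $H_k(E;\mathbb Z)$. Rationally, $\lambda_i=\sum_jB_{ij}\mu_j$. Therefore
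$$|H_k(D;\mathbb Z)|=|G|\,|\det B|=1 .$$
Since $D$ is $(k-1)$-connected, duality shows that it is contractible.

Every real $k$-cycle in $E$ bounds moderately in $W_1$, so it is moderately homologous in $E$ to a combination of meridians. Since $B^{-1}=Q$ is moderate, it is then moderately homologous to a combination of longitudes. These bound in $D$. By Lemma 6.1, $D$ is gapped. This completes the proof of Proposition 5.1. ∎

## 7. Quantitative smooth bordism

*Proof of Theorem B.* Apply Theorem D with $T=2^{C\Delta(M)^2}$, as in Section 5. The triangulation of $M\times1$ has the required properties. Lemma 4.1(1), followed by a bounded rescaling, gives the estimate for $V(M)$. ∎

*Proof of Theorem C.* Differentiating a smooth triangulation at an interior point of a simplex gives a complete simplicial fan in the normal space. So every link is isomorphic to a geodesic triangulation of a round sphere. By Lemma 2.1(2), its filling constant is polynomial in $N$.

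In a 3-dimensional link, the dual graph consists of $O(N)$ geodesic arcs. A generic sweepout by concentric spheres has at most one critical point inside each arc, so the polytopality is $O(N)$. Theorem D therefore applies with $T=N^C$, and Lemma 4.1(1) bounds $V(M)$.

If $M$ is null-cobordant, [CDMW] gives a smooth filling of complexity polynomial in $V(M)$. Such a filling has a smooth triangulation with polynomially many simplices [MW, Appendix A]. ∎

**Remark 7.1.** We explain why Theorem B needs an exponential, by modifying the quadratic example in [MW, §2.1]. Plumb 4-disc bundles over $S^4$ along a path, with Euler numbers
$$\underbrace{4,\dots,4}_{r},\ 0,\ \underbrace{-4,\dots,-4}_{r},\ 0 .$$
A segment $(a,0,b)$ contracts to $(a+b)$ after splitting off a hyperbolic plane. So the intersection matrix $Q$ is unimodular of signature zero. The cofactor formula gives $|(Q^{-1})_{1,r+1}|\ge3^{r-1}$.

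Give the first bundle Pontryagin number $\pm224$, the $(r+1)$st Pontryagin number $224$, and the others $0$. The boundary is a homotopy sphere with vanishing Eells–Kuiper invariant [EK], so it can be capped by a smooth disc. Let $M$ be the resulting closed manifold.

Triangulating the plumbing and coning its boundary shows that $\Delta(M)=O(r)$. For one choice of sign, $|p_1^2[M]|\ge3^{r-1}$. Chern–Weil theory then gives $V(M)\ge c\,3^r$.
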